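# Gordon's theorem in $O(N\log m)$ time: fast embeddings with no loss in dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $m\le N$ we construct a random $m\times N$ matrix that can be applied in $O(N\log m)$ operations and embeds every subset of $\mathbb R^N$ as well as a Gaussian matrix does, up to a universal constant. This gives fast Johnson–Lindenstrauss transforms, restricted isometries and manifold embeddings with the Gaussian number of rows in every parameter range. Earlier near-linear-time constructions lost logarithmic factors once the complexity of the set exceeded roughly $\sqrt N$. A second fast construction reproduces the sharp Gaussian phase transition for every convex cone.

## 1. Introduction

Write $|x|$ for the Euclidean norm and $B^n$ for the unit ball. For a bounded set $T$, let $\operatorname{rad}T=\sup_{x\in T}|x|$, and let $w(T)=\mathbb E\sup_{x\in T}\langle g,x\rangle$ be its Gaussian width. The letters $C,c$ denote positive universal constants. The *cost* of a matrix is the number of arithmetic operations and data moves needed to apply it or its transpose.

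Gordon's theorem [Go] says that a Gaussian matrix with $m\approx\varepsilon^{-2}w(T)^2$ rows preserves norms on $T\subset S^{N-1}$ up to a factor $1\pm\varepsilon$. Its cost is of order $mN$. Yap, Wakin and Rozell [YWR] showed that fast structured matrices embed manifolds, at the price of several factors of $\log N$ in the number of rows. The underlying question is whether speed requires any extra rows.

### Previous results

* **Finite sets.** Following Ailon and Chazelle [AC], Ailon and Liberty [AL] embedded $P$ points in dimension $m=O(\varepsilon^{-2}\log P)$ at cost $O(N\log m)$, provided $m\le N^{1/2-\gamma}$. Jain, Pillai, Sah, Sawhney and Smith [JPSSS] obtain this dimension at cost $O(N\log N)$ when $\log P\lesssim\varepsilon\sqrt N$, up to logarithms. See also [BK, Chi].
* **Sparse vectors.** Ailon and Rauhut [AR] gave fast optimal restricted isometries for sparsity $s\lesssim\sqrt N/\log N$. For general $s$ and fixed distortion, Burstein, Iosevich and Krause [BIK] recently showed that $O(s\log s\log(eN/s))$ random Fourier or Walsh rows suffice. For Walsh matrices the extra logarithm is necessary in general [BLLMR].
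* **General sets.** Oymak, Recht and Soltanolkotabi [ORS] obtained $m=O(\varepsilon^{-2}w(T)^2\log^4N)$; see [IST] for refinements and manifolds. Sun and Xu [SX] recently replaced $\log^4N$ by $\log^4(e+w(T)/\varepsilon)$. They ask whether Hadamard-based embeddings can attain the Gaussian bound.

### Results

We remove both the logarithmic losses and the restrictions on the range. Our matrices are built from Walsh–Hadamard transforms of several sizes, signs and permutations.

**Theorem 1 (fast Gordon theorem).** *For all $1\le m\le N$ there is a random $m\times N$ matrix $A$ of cost $O(N\log 2m)$ with the following properties.*

*(i) For every unit vector $x$ and every $t\ge0$,*
$$\mathbb P\big(\big||Ax|^2-1\big|>t\big)\le 2e^{-cm\min(t,t^2)}.$$

*(ii) For every bounded $T\subset\mathbb R^N$ and every $u\ge0$, with probability at least $1-2e^{-u^2}$,*
$$\sup_{x\in T}\big||Ax|-|x|\big|\le C\,\frac{w(T)+u\operatorname{rad}T}{\sqrt m}.$$

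**Corollary 2.** *Let $0<\varepsilon,\rho<1$ and $m\ge C\varepsilon^{-2}(\kappa+\log(2/\rho))$. For any one of the following sets, with probability at least $1-\rho$, the matrix $A$ preserves all pairwise distances up to a factor $1\pm\varepsilon$.*

| Set | $\kappa$ |
|---|---|
| $P$ points | $\log P$ |
| $s$-sparse vectors | $s\log(eN/s)$ |
| $n_1\times n_2$ matrices of rank at most $r$ | $r(n_1+n_2)$ |
| a compact $k$-dimensional submanifold $\mathcal M$ | $k+\log_+\big(\operatorname{vol}(\mathcal M)(R\sqrt k/\tau)^k\big)$ |

*Here $1/\tau$ is the condition number and $R$ is the geodesic regularity at resolution $\tau$, as defined in [YWR].*

In particular, the ambient dimension disappears from the manifold bound of [YWR]. Theorem 1 follows from two results about orthogonal matrices. Define
$$\Delta_M(s)=\max\{|\langle Mu,v\rangle|:\ u,v\in B^n\text{ each have at most }s\text{ nonzero entries}\}.$$

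**Theorem 3 (a fast uncertainty principle at all scales).** *There is a universal $C_0$ with the following property. For $n$ a power of two, one can sample in time $O(n\log n)$ a matrix $W\in O(n)$ of cost $O(n\log n)$ such that, with probability at least $1-\exp(-n^{1/10})$,*
$$\Delta_W(s)\le C_0(s/n)^{1/60}\qquad\text{for all }s>0.\tag{1}$$

**Theorem 4 (fast subgaussian rotations).** *There is a universal $K$ such that, for $n$ a power of two, there is a random $U\in O(n)$ of cost $O(n\log n)$ with*
$$\mathbb E\exp\langle Ux,y\rangle\le\exp\Big(\frac{K^2|x|^2|y|^2}{2n}\Big)\qquad\text{for all }x,y\in\mathbb R^n.\tag{2}$$

When $m$ is proportional to $N$, we can also recover the sharp Gaussian constants. Given nonempty compact $X,Y\subset B^N$ and a function $h$ that is $1$-Lipschitz in each variable, put
$$\Phi(M)=\min_{x\in X}\max_{y\in Y}\big(\langle Mx,y\rangle+h(x,y)\big).$$
Let $G$ be an $N\times N$ matrix with independent $\mathcal N(0,1/N)$ entries.

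**Theorem 5 (fast universality).** *For every $N$ and $0<\varepsilon<1/2$ there is a random $N\times N$ matrix $\Gamma$ of cost $O(\varepsilon^{-7}N\log 2N)$ such that, for every choice of $X,Y,h$,*
$$\mathbb P\big(|\Phi(\Gamma)-\mathbb E\Phi(G)|>\varepsilon\big)\le Ce^{-c\varepsilon^3N}.$$

**Corollary 6.** *Let $\Gamma_m$ consist of the first $m<N$ rows of $\Gamma$. Let $\mathcal C\ne\{0\}$ be a closed convex cone and put $\omega=w(\mathcal C\cap S^{N-1})$. With probability at least $1-Ce^{-c\varepsilon^3N}$:*

* *$\mathcal C\cap\ker\Gamma_m=\{0\}$ if $\sqrt m>\omega+\varepsilon\sqrt N+1$;*
* *$\mathcal C\cap\ker\Gamma_m\ne\{0\}$ if $\sqrt m<\omega-\varepsilon\sqrt N-1$.*

This is the phase transition that governs convex signal recovery. For arbitrary cones it was known for Gaussian matrices [ALMT] and for matrices with independent entries [OT].

**Sampling and constants.** The distributions in Theorems 1, 4 and 5 use one fixed matrix $W$ satisfying (1), together with fresh signs and permutations. This $W$ depends only on the dimension. Drawing it by Theorem 3 adds a one-time failure probability of at most $\exp(-n^{1/10})$, where $n>m/2$ in Theorem 1. We do not give an efficient way to certify (1). The universal constants are very large and have not been optimized.

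### The main idea

We construct a random orthogonal layer of cost $O(n\log(1/\theta))$. It maps any fixed vector to the sum of an error of size $O(\theta)$, a part that concentrates strongly, and a member of a list of size $\exp(\theta^{21}n)$. The list does not depend on the input. The layer therefore reduces a problem about $\exp(\theta^{20}n)$ vectors to the same problem about $\exp(\theta^{21}n)$ vectors. When layers are nested, their errors are summable and their costs form a geometric series.

Spreading vectors with expanders and local transforms goes back to Indyk [In] and Guruswami, Lee and Razborov [GLR]. Splitting vectors into sparse and flat parts is familiar from [KW], and iterated randomization with $\ell_4$ estimates from [AL]. The passage from Theorem 3 to Theorem 4 is analogous to the randomization of fast codes in [DI].

## 2. Tools

A *sign matrix* is a diagonal matrix with independent uniform $\pm1$ entries. We write $\xi$ for a vector of such signs and $H_b$ for the orthogonal Walsh–Hadamard matrix of order $b$, which has cost $O(b\log b)$.

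**Splitting.** To *split $x\in B^n$ at level $s$* is to write $x=u+v$, where $u$ retains the entries with $x_i^2>1/s$. Then $u$ is $s$-sparse and $v$ is *$s$-flat*, meaning $\|v\|_\infty^2\le1/s$. If $v$ is $s$-flat and the sign matrix $D$ is independent of $(v,y)$, Hoeffding's inequality gives
$$\mathbb P(|\langle Dv,y\rangle|>t|y|)\le2e^{-st^2/2}.\tag{3}$$

**Nets.** For $1\le s\le n$ and $0<\eta\le1$, take an $\eta$-net in each coordinate unit ball of dimension $\lfloor s\rfloor$. Their union $\mathcal N(s,\eta)$ can be chosen with
$$\log\#\mathcal N(s,\eta)\le s\log\frac{3en}{\eta s}.\tag{4}$$
As usual, $\Delta_M(s)\le2\max|\langle Mu,v\rangle|$, with the maximum over $u,v\in\mathcal N(s,1/4)$.

We also use three published results.

**Talagrand's concentration inequality** (see [Le]). If $f$ is convex and $\lambda$-Lipschitz, then $\mathbb P(f(\xi)>\mathbb Ef(\xi)+C\lambda t)\le2e^{-t^2}$.

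**Talagrand's comparison theorem** ([Ve, §§8.5–8.6]). Suppose $Z_0=0$ and $\|Z_x-Z_y\|_{L^p}\le\sigma\sqrt p\,|x-y|$ for all $x,y$ and $p\ge1$. Then $\sup_{x\in T}|Z_x|\le C\sigma(w(T)+u\operatorname{rad}T)$ with probability at least $1-2e^{-u^2}$.

**The Rudelson–Vershynin lemma** ([RV]; see also [FR, Chapter 12]). Let $b\ge2$ and $a_1,\dots,a_b\in[-1,1]^b$. With maxima over $S\subset[b]$ of size at most $s$,
$$\mathbb E\max_S\Big\|\sum_i\xi_i(a_i)_S(a_i)_S^{\mathsf T}\Big\|\le C\sqrt s\,\log^2b\ \max_S\Big\|\sum_i(a_i)_S(a_i)_S^{\mathsf T}\Big\|^{1/2}.$$

Apply the last result to the rows of $\sqrt bH_b$ and sets of size at most $2s$. It gives $\mathbb E\Delta_{H_bDH_b}(s)\le C\sqrt{s/b}\log^2b$. As a function of the signs, $\Delta_{H_bDH_b}(s)$ is convex and $\sqrt{s/b}$-Lipschitz, because $\|H_bu\|_\infty\le\sqrt{s/b}$ for $s$-sparse $u\in B^b$. Hence
$$\mathbb P\Big(\Delta_{H_bDH_b}(s)>C\sqrt{s/b}\,(\log^2b+t)\Big)\le2e^{-t^2}.\tag{5}$$

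## 3. Proof of Theorem 3

Fix a sufficiently small universal constant $\theta_0\le8^{-20}$.

### 3.1 One layer

Let $\theta\le\theta_0$ and $n\ge\theta^{-60}$. Choose a power of two $b\in[\theta^{-31},2\theta^{-31})$ and divide the coordinates into $n/b$ blocks of size $b$. A *$\theta$-layer* is the random orthogonal matrix
$$L=D_2\,Q_2\,\Pi\,D_1\,Q_1\,D_0 .$$
The factors are independent. The $D_i$ are sign matrices and $\Pi$ is a uniform permutation matrix. Each $Q_i$ is block diagonal, with independent blocks distributed as $H_bDH_b$. The cost of $L$ is $O(n\log(1/\theta))$.

**Lemma 7.** *With probability at least $1-3\exp(-\theta^{53}n/2)$, the triple $(Q_1,Q_2,\Pi)$ has the following property. There is a set $\mathcal Z\subset2B^n$, determined by the factors of $L$, with $\log\#\mathcal Z\le\theta^{21}n$, such that for every fixed $x\in B^n$ we can write*
$$Lx=z+f+d,\qquad z\in\mathcal Z,\quad |d|\le4\theta,$$
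*where, for every fixed $y$,*
$$\mathbb P_{D_0,D_1,D_2}\big(|\langle f,y\rangle|>3\theta|y|\big)\le6\exp(-\theta^{19}n/2).\tag{6}$$

*Proof.* **Step 1: the good event.** Call a diagonal block $Q$ of $Q_i$ *bad* if $\Delta_Q(\theta^3b)>\theta$. We require two properties.

(a) In each $Q_i$, at most a $\theta^{22}$ fraction of the blocks are bad.

(b) For every union of blocks $S$ with $\#S\le\theta^9n$, at most a $\theta^{22}$ fraction of the blocks contain more than $\theta^8b$ elements of $\Pi(S)$.

Put $\ell=\lceil\theta^{22}n/b\rceil$. By (5) with $t=\theta^{-1/4}$, a block is bad with probability at most $2\exp(-\theta^{-1/2})\le\theta^{23}$. So (a) fails for a given $Q_i$ with probability at most
$$\binom{n/b}{\ell}\theta^{23\ell}\le(e\theta)^\ell\le\exp(-\theta^{53}n/2).$$

If (b) fails for $S$, then some union $S'$ of $\ell$ blocks contains at least $j=\lceil\theta^8\ell b\rceil$ elements of $\Pi(S)$. For fixed $S,S'$, this has probability at most
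$$\binom{\ell b}{j}\theta^{9j}\le(e\theta)^j\le\exp(-\theta^{30}n).$$
There are at most $4^{n/b}\le\exp(2\theta^{31}n)$ pairs $(S,S')$. Thus (b) also fails with probability at most $\exp(-\theta^{53}n/2)$. From now on, fix a triple satisfying (a) and (b).

**Step 2: scattered vectors.** Call $u\in B^n$ *scattered* if it has at most $\theta^8b$ nonzero entries in each block, apart from an exceptional $\theta^{22}$ fraction of the blocks. We claim that for such $u$ and $i\in\{1,2\}$,
$$Q_iu=Q_iz+v+d,\tag{7}$$
where $z\in B^n$ is $3\theta^{22}n$-sparse, $v$ is $\theta^{17}n$-flat, and $|d|\le\theta$.

Let $z$ retain those entries of $u$ that lie in exceptional blocks, lie in bad blocks of $Q_i$, or have square exceeding $1/(\theta^{22}n)$. Each class has at most $\theta^{22}n$ entries. Put $u'=u-z$. In each block $I$,
$$|u'_I|^2\le\frac{\theta^8b}{\theta^{22}n}=\frac{\theta^3b}{\theta^{17}n}.$$
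Split $Q_iu'=d+v$ at level $\theta^{17}n$. Since $Q_i$ preserves block norms, $d$ has at most $\theta^3b$ nonzero entries in each block. The same is true of $u'$, which also vanishes on bad blocks. Therefore
$$|d_I|^2=\langle (Q_iu')_I,d_I\rangle\le\theta|u'_I||d_I|$$
for every $I$. It follows that $|d|\le\theta$, proving (7).

**Step 3: an arbitrary vector.** Split $x=u+v_0$ at level $\theta^{17}n$. Let $S$ be the union of the blocks in which $u$ has more than $\theta^8b$ nonzero entries. Then $\#S\le\theta^9n$.

The vector $D_0u_{S^c}$ is scattered by the definition of $S$. The vector $\Pi D_1Q_1D_0u_S$ is supported on $\Pi(S)$, so it is scattered by (b). Apply (7) to the first with $i=1$ and to the second with $i=2$, obtaining $z_i,v_i,d_i$. With $O=D_2Q_2\Pi$, we get
$$Lx=\big(OD_1Q_1z_1+D_2Q_2z_2\big)+f+\big(OD_1d_1+D_2d_2\big),$$
where
$$f=OD_1Q_1D_0v_0+OD_1v_1+D_2v_2 .$$
For $i=0,1,2$, the flat vector $v_i$ depends only on the $D_j$ with $j<i$. The orthogonal matrix to the left of $D_iv_i$ depends only on those with $j>i$. Hence (3) applies to each of the three terms of $f$, which gives (6).

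Finally, replace $z_1,z_2$ by nearest points of $\mathcal N=\mathcal N(3\theta^{22}n,\theta)$. The total error is then at most $4\theta$, and we may take
$$\mathcal Z=\{OD_1Q_1z_1+D_2Q_2z_2:\ z_1,z_2\in\mathcal N\}.$$
By (4), $\log\#\mathcal Z\le C\theta^{22}n\log(1/\theta)\le\theta^{21}n$. ∎

### 3.2 Passing to larger families

Call a random $M\in O(n)$ *$(k,\varepsilon,q)$-decorrelating* if, for all deterministic $X,Y\subset B^n$ of cardinality at most $e^k$,
$$\mathbb P\Big(\max_{x\in X,\,y\in Y}|\langle Mx,y\rangle|>\varepsilon\Big)\le q.$$
This property is preserved when $M$ is multiplied on both sides by a pair of orthogonal matrices independent of $M$.

**Lemma 8.** *Let $M$ be $(\theta^{21}n,\varepsilon,q)$-decorrelating. Let $L,L'$ be $\theta$-layers, with $M,L,L'$ independent. Then $L'^{\mathsf T}ML$ is*
$$\big(\theta^{20}n,\ \ 4\varepsilon+21\theta,\ \ q+18e^{-\theta^{53}n/2}\big)\text{-decorrelating}.$$

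*Proof.* Condition on triples satisfying Lemma 7 for both layers. Let $X,Y$ have cardinality at most $\exp(\theta^{20}n)$. For $x\in X$ and $y\in Y$, write $Lx=z+f+d$ and $L'y=z'+f'+d'$. Then
$$\langle MLx,L'y\rangle=\langle Mz,z'\rangle+\langle f+d,M^{\mathsf T}L'y\rangle+\langle Mz,f'+d'\rangle .$$

The sets $\mathcal Z/2,\mathcal Z'/2\subset B^n$ are independent of $M$. With probability at least $1-q$, the first term therefore has absolute value at most $4\varepsilon$ for all pairs simultaneously.

The vector $M^{\mathsf T}L'y\in B^n$ is independent of the signs of $L$. The vector $Mz\in2B^n$ is independent of the signs of $L'$. By (6), the other two terms have absolute values at most $7\theta$ and $14\theta$, except with probability $12\exp(-\theta^{19}n/2)$.

A union bound over the at most $\exp(2\theta^{20}n)$ pairs gives failure probability at most $12\exp(-\theta^{53}n/2)$ for these terms. The initial conditioning contributes at most $6\exp(-\theta^{53}n/2)$. ∎

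### 3.3 Nesting the layers

For $n$ below any fixed constant, $W=I$ satisfies (1) after enlarging $C_0$. So assume that $n$ is large. Put $\theta_{j+1}=\theta_j^{21/20}$, and let $J$ be the first index with $\theta_J<n^{-1/60}$. Then $1\le J=O(\log\log n)$ and $\theta_J\ge n^{-7/400}$. With all factors independent, define
$$M_J=D'(H_nD''H_n)D,\qquad M_j=L_j'^{\mathsf T}M_{j+1}L_j\quad(0\le j<J),\qquad W=M_0,$$
where $D,D',D''$ are sign matrices and $L_j,L_j'$ are $\theta_j$-layers.

The numbers $\log(1/\theta_j)$ grow geometrically, so their sum is $O(\log n)$. Both the cost of $W$ and the time needed to sample its factors are therefore $O(n\log n)$.

Put $q_*=18\exp(-n^{7/60}/2)$. We claim that
$$M_j\text{ is }\big(\theta_j^{20}n,\ 42\theta_j,\ (J-j+1)q_*\big)\text{-decorrelating}.\tag{8}$$

For $j=J$, write $\theta=\theta_J$ and $Q=H_nD''H_n$. By (5) with $t=\theta^{-7}$, we have $\Delta_Q(\theta^{17}n)\le\theta$ except with probability $2\exp(-\theta^{-14})$. Split $x=u+v$ and $y=u'+v'$ at level $\theta^{17}n$. Then
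$$\langle M_Jx,y\rangle=\langle QDu,D'u'\rangle+\langle QDv,D'y\rangle+\langle QDu,D'v'\rangle .$$
The first term is bounded by $\Delta_Q(\theta^{17}n)$, and (3) applies to the other two. So the sum has absolute value at most $3\theta$ on all of $X\times Y$, except with probability
$$2\exp(-\theta^{-14})+4\exp(2\theta^{20}n-\theta^{19}n/2)\le q_*.$$

For $j<J$, (8) follows by downward induction from Lemma 8, since
$$\theta_{j+1}^{20}=\theta_j^{21},\qquad\theta_{j+1}\le\theta_j/8,\qquad\theta_j^{53}n\ge n^{7/60}.$$

The outer layers are independent of $M_j$, so (8) also holds with $W$ in place of $M_j$, for every $j$. Put $s_j=\theta_j^{21}n$. By (4), $\log\#\mathcal N(s_j,1/4)\le\theta_j^{20}n$. Thus, except with probability $(J+1)^2q_*\le\exp(-n^{1/10})$,
$$\Delta_W(s_j)\le84\,\theta_j\qquad(0\le j\le J).$$

This implies (1) by monotonicity of $\Delta_W$:

* If $s_{j+1}<s\le s_j$, then $\theta_j=(s_{j+1}/n)^{20/441}\le(s/n)^{1/60}$.
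* If $1\le s\le s_J$, then $\theta_J<n^{-1/60}\le(s/n)^{1/60}$.
* If $s>s_0$, use $\Delta_W(s)\le1$. If $s<1$, then $\Delta_W(s)=0$. ∎

## 4. Proof of Theorem 4

Fix $W$ satisfying (1). Using independent sign matrices, define
$$V=H_nD_{60}\,(WD_{59})\cdots(WD_0),\qquad U=V'^{\mathsf T}DV,$$
where $V'$ is an independent copy of $V$. The cost of $U$ is $O(n\log n)$.

Fix an integer $1\le p\le n$ and put $\delta=p/n$. Let $\|a\|_{[p]}$ be the Euclidean norm of the $p$ entries of $a$ that are largest in absolute value. Define also the norm
$$\|a\|_{(p)}=\inf_{a=a'+a''}\big(|a'|+p^{1/4}\|a''\|_4\big).$$
Both norms are at most $|a|$. Let $x$ be a unit vector.

**Step 1.** *The vector $a=(WD_{59})\cdots(WD_0)x$ satisfies $\big\|\,\|a\|_{[p]}\big\|_{L^p}\le C\delta^{1/4}$.*

Put $s=\delta^{1/4}n\ge p$ and $x_0=x$. Recursively, split $x_j=u_j+v_j$ at level $s$ and set $x_{j+1}=WD_ju_j$. Then
$$a=x_{60}+\sum_{j=0}^{59}O_jD_jv_j,$$
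where $O_j$ is orthogonal and $(O_j,v_j)$ is independent of $D_j$.

Any $\lfloor s\rfloor$ entries of $x_{j+1}$ have norm at most $\Delta_W(s)|u_j|$. Iterating this and using (1),
$$\|x_{60}\|_{[p]}\le\Delta_W(s)^{60}\le C_0^{60}\delta^{1/4}.$$
For any $v$ we have $\|v\|_{[p]}\le2\max_{y\in\mathcal N(p,1/2)}|\langle v,y\rangle|$. By (3), (4) and a union bound,
$$\big\|\,\|O_jD_jv_j\|_{[p]}\big\|_{L^p}\le C\sqrt{\frac{p\log(6e/\delta)}s}=C\delta^{3/8}\sqrt{\log(6e/\delta)}\le C\delta^{1/4}.$$
Summing over $j$ proves the claim.

**Step 2.** *We have $\big\|\,\|Vx\|_{(p)}\big\|_{L^p}\le C\delta^{1/4}$.*

Condition on $a$ and write $a=a'+a''$, where $a'$ retains the $p$ largest entries. Then $\|H_nD_{60}a'\|_{(p)}\le\|a\|_{[p]}$.

As a function of the signs, $\|H_nD_{60}a''\|_{(p)}$ is convex, with Lipschitz constant at most $\|a''\|_\infty\le\|a\|_{[p]}/\sqrt p$. Each coordinate of $H_nD_{60}a''$ has fourth moment at most $3/n^2$, so the mean of this function is at most $(3\delta)^{1/4}$. By Talagrand's concentration inequality, the conditional $L^p$ norm of $\|Vx\|_{(p)}$ is at most $C\delta^{1/4}+C\|a\|_{[p]}$. Now apply Step 1.

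**Step 3.** *For fixed vectors $a,b$, we have $\|\langle Da,b\rangle\|_{L^p}\le2\|a\|_{(p)}\|b\|_{(p)}$.*

By bilinearity and symmetry, it suffices to bound the left side by each of
$$|a||b|,\qquad\sqrt p\,\|a\|_4\|b\|_4,\qquad2p^{1/4}|a|\,\|b\|_4.$$
The first bound is Cauchy–Schwarz. The second follows from Khintchine's inequality $\|\sum\xi_ic_i\|_{L^p}\le\sqrt p\,|c|$.

For the third, the $p$ largest entries of $b$ have norm at most $p^{1/4}\|b\|_4$, and we apply Cauchy–Schwarz to them. The other entries have absolute value at most $p^{-1/4}\|b\|_4$, and we apply Khintchine's inequality to those.

**Conclusion.** For unit vectors $x,y$, Steps 2 and 3 and independence give
$$\|\langle Ux,y\rangle\|_{L^p}\le2\,\big\|\,\|Vx\|_{(p)}\big\|_{L^p}\,\big\|\,\|V'y\|_{(p)}\big\|_{L^p}\le C\sqrt{p/n}.$$
For $p>n$ the same bound holds because $|\langle Ux,y\rangle|\le1$. The variable $\langle Ux,y\rangle$ is symmetric, so expanding its moment generating function gives (2). ∎

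**Remark (optimality for rotation circuits).** Our $U$ is a product of $O(n\log n)$ plane rotations and signed permutations. Ailon's entropy argument [Ai] shows that (2) requires this many rotations.

Let $\operatorname{Ent}(U)=-\sum U_{ij}^2\log U_{ij}^2$, which vanishes at the identity and is unchanged by signed permutations. Rotating two rows preserves their combined squared mass in each column, so it changes $\operatorname{Ent}$ by at most $2\log2$. On the other hand, Jensen's inequality and (2) give
$$\mathbb E\operatorname{Ent}(U)\ge-n\log\Big(\frac1n\sum_{i,j}\mathbb EU_{ij}^4\Big)\ge n\log\frac n{CK^4}.$$

## 5. Proofs of Theorem 1 and Corollary 2

Let $n$ be the largest power of two not exceeding $m$. Pad $x\in\mathbb R^N$ with zeros and cut it into $r=\lceil N/n\rceil$ pieces $x_i\in\mathbb R^n$. With independent copies $U_i$ of $U$, define
$$Ax=\sum_{i=1}^rU_ix_i\in\mathbb R^n\subset\mathbb R^m.$$
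The cost is $O(N\log2m)$.

**Part (i).** Let $|x|=1$ and $\sigma^2=K^2/n$. For $I\subset[r]$, put $Y_I=\sum_{i\in I}U_ix_i$. By (2), $\mathbb Ee^{\langle Y_I,y\rangle}\le e^{\sigma^2|y|^2/2}$. Since each $U_i$ is orthogonal, averaging over a uniform subset $I$ gives
$$|Ax|^2-1=\sum_{i\ne j}\langle U_ix_i,U_jx_j\rangle=4\,\mathbb E_I\langle Y_I,Y_{I^c}\rangle .$$
For fixed $I$ and an independent standard Gaussian vector $g\in\mathbb R^n$,
$$\mathbb Ee^{4\lambda\langle Y_I,Y_{I^c}\rangle}\le\mathbb Ee^{8\lambda^2\sigma^2|Y_I|^2}=\mathbb Ee^{4\lambda\sigma\langle Y_I,g\rangle}\le\mathbb Ee^{8\lambda^2\sigma^4|g|^2}\le e^{C\lambda^2/n}$$
whenever $|\lambda|\le cn$. Jensen's and Markov's inequalities give (i).

**Part (ii).** We adapt the increment argument of [LMPV]. Put $Z_x=|Ax|-|x|$. For unit $x$, part (i) and the inequality $|a-1|\le\min(|a^2-1|,|a^2-1|^{1/2})$, valid for $a\ge0$, give
$$\big\||Ax|^2-1\big\|_{L^p}\le C\big(\sqrt{p/m}+p/m\big),\qquad\|Z_x\|_{L^p}\le C\sqrt{p/m}.\tag{9}$$
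By Talagrand's comparison theorem, it suffices to prove
$$\|Z_x-Z_y\|_{L^p}\le C\sqrt{p/m}\,|x-y|.\tag{10}$$

First let $x,y$ be unit vectors and put $v=x-y$. We always have $|Z_x-Z_y|\le|Av|\le|v|+|Z_v|$. This proves (10) for $p\ge m$.

For $p\le m$, the identity $(Z_x-Z_y)(2+Z_x+Z_y)=\langle Av,A(x+y)\rangle$ gives
$$2|Z_x-Z_y|\le|\langle Av,A(x+y)\rangle|+(|Z_x|+|Z_y|)\,|Av|.$$
Since $v\perp x+y$, polarization and (9) bound the $L^p$ norm of the first term by $C\sqrt{p/m}\,|v|$. Cauchy–Schwarz and (9) give the same bound for the second term.

By homogeneity, (10) holds whenever $|x|=|y|$. If $|x|>|y|$, put $x'=|y|x/|x|$. Then $Z_x-Z_{x'}=(|x|-|y|)Z_{x/|x|}$ and $|x'-y|\le2|x-y|$, so (10) holds in general. ∎

**Proof of Corollary 2.** Apply (ii) to the set $T$ of normalized differences. It suffices to check that $w(T)^2\le C\kappa$. For the first three sets this is standard [Ve].

For manifolds, Lemmas B.1 and C.1 of [YWR], together with the count preceding their Lemma C.2, cover $T$ at radius $t\le1$ by at most
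$$2\operatorname{vol}(\mathcal M)^2\Big(\frac{CR\sqrt k}{\tau t^2}\Big)^{2k}\Big(1+\frac4t\Big)^{2k+1}$$
balls. The logarithm of this number is at most $C\kappa+Ck\log(1/t)$. Dudley's integral gives $w(T)\le C\sqrt\kappa$. ∎

## 6. Proofs of Theorem 5 and Corollary 6

We may assume that $N=n$ is a power of two. Otherwise, take a power of two $n\in(N,2N)$, use accuracy $\varepsilon/2$, and multiply the upper left $N\times N$ corner by $\sqrt{n/N}$.

Let $r=\lceil C_1\varepsilon^{-7}\rceil$, with $C_1$ a large constant, and put $\ell=\log r$. Define an isometry $\Psi:\mathbb R^n\to\mathbb R^{rn}$ and the matrix $\Gamma$ by
$$\Psi x=r^{-1/2}(U_1x,\dots,U_rx),\qquad\Gamma=\sqrt r\,\Psi^{\mathsf T}D\Pi\Psi .$$
Here the $U_i$ are copies of $U$, $D=\operatorname{diag}(\xi)$ is a sign matrix, and $(\Pi v)_i=v_{\pi(i)}$ for a uniform permutation $\pi$. All of these are independent. The cost is $O(rn\log2n)$, and $\|\Gamma\|\le\sqrt r$.

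We use smoothing and Lindeberg replacement, as in [Cha, OT].

**Step 1: truncation.** For unit vectors $x,y$, (2) gives $\mathbb Ee^{\lambda\langle\Psi x,y\rangle}\le e^{K^2\lambda^2/(2rn)}$. Take a union bound over $1/4$-nets of $B^n$ and of the $n$-sparse vectors in $B^{rn}$. With probability at least $1-2e^{-n}$,
$$\|\Psi x\|_{[n]}\le\eta:=C\sqrt{\ell/r}\qquad\text{for all }x\in B^n.$$
Fix such a $\Psi$. Let $f(x)$ be $\Psi x$ with its $n$ largest entries set to zero. Then $|\Psi x-f(x)|\le\eta$ and $\|f(x)\|_\infty\le\eta/\sqrt n$.

Put $c_i(x,y)=\sqrt r\,f(x)_{\pi(i)}f(y)_i$ and $Z_{xy}=\sum_{i=1}^{rn}\xi_ic_i(x,y)$. The sum $Z_{xy}$ is obtained from the sum for $\langle\Gamma x,y\rangle$ by omitting two sets of at most $n$ indices each. Hence, for $x,y\in B^n$,
$$|\langle\Gamma x,y\rangle-Z_{xy}|\le2\sqrt r\,\eta^2\le\frac{C\ell}{\sqrt r},\qquad|c_i(x,y)|\le\frac{C\ell}{n\sqrt r}.\tag{11}$$

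**Step 2: discretization.** Choose $1/r$-nets $X_0\subset X$ and $Y_0\subset Y$, each of size at most $(3r)^n$. Put
$$F(z)=\min_{x\in X_0}\max_{y\in Y_0}\big(z_{xy}+h(x,y)\big),\qquad Z^G_{xy}=\langle Gx,y\rangle .$$
Passing to the nets changes $\Phi(M)$ by at most $2(\|M\|+1)/r$. By (11) and $\mathbb E\|G\|\le2$,
$$|\Phi(\Gamma)-F(Z)|+|\mathbb E\Phi(G)-\mathbb EF(Z^G)|\le C\ell/\sqrt r.\tag{12}$$

**Step 3: covariances.** Given $\pi$, the covariance of $Z_{xy}$ and $Z_{x'y'}$ is $\sum_ic_i(x,y)c_i(x',y')$. Its mean over $\pi$ is
$$\frac{\langle f(x),f(x')\rangle\langle f(y),f(y')\rangle}n=\frac{\langle x,x'\rangle\langle y,y'\rangle+O(\eta)}n .$$
By (11), a transposition changes this covariance by at most $a=C\ell^2/(rn^2)$. Maurey's inequality for permutations (see [Le]) bounds the probability of a deviation larger than $t$ by $2\exp(-ct^2/(rna^2))$.

Take $t=C\ell^3/(n\sqrt r)$ and a union bound over at most $(3r)^{4n}$ quadruples. With probability at least $1-2e^{-n}$, the covariance matrices of $Z$ and $Z^G$ on $X_0\times Y_0$ differ entrywise by at most $C\ell^3/(n\sqrt r)$. Fix such a $\pi$.

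**Step 4: comparison.** For $\beta>0$, define
$$F_\beta(z)=-\frac1\beta\log\sum_{x\in X_0}\Big(\sum_{y\in Y_0}e^{\beta(z_{xy}+h(x,y))}\Big)^{-1}.$$
Then $|F-F_\beta|\le Cn\ell/\beta$.

For $j=1,2,3$, the absolute values of the $j$th-order partial derivatives of $\beta^{-1}\log\sum_i e^{\beta z_i}$ sum to at most $C\beta^{j-1}$. The function $F_\beta$ is a composition of two such soft maxima, up to signs and shifts. By the chain rule, it satisfies the same bounds.

Replace the $\xi_i$ one at a time by independent standard Gaussians. By Taylor's theorem and (11), this changes $\mathbb EF_\beta(Z)$ by at most
$$C\beta^2\sum_i\|c_i\|_\infty^3\le\frac{C\beta^2\ell^3}{n^2\sqrt r}.$$
Next, interpolate between the resulting Gaussian vector and $Z^G$. Gaussian integration by parts bounds the change by $C\beta$ times the largest covariance difference. Taking $\beta=nr^{1/6}$ gives
$$|\mathbb E_\xi F(Z)-\mathbb EF(Z^G)|\le C\Big(\frac{n\ell}\beta+\frac{\beta^2\ell^3}{n^2\sqrt r}+\frac{\beta\ell^3}{n\sqrt r}\Big)\le C\ell^3r^{-1/6}.\tag{13}$$
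For $C_1$ large, the bounds in (12) and (13) sum to at most $\varepsilon/2$.

Finally, flipping $\xi_i$ changes $F(Z)$ by at most $2\|c_i\|_\infty$. The bounded differences inequality gives
$$\mathbb P_\xi\big(|F(Z)-\mathbb E_\xi F(Z)|>\varepsilon/2\big)\le2e^{-c\varepsilon^2n/\ell^2}\le2e^{-c\varepsilon^3n}.$$
This proves Theorem 5. ∎

**Proof of Corollary 6.** For compact $X,Y\subset S^{N-1}$ and $h=0$, Gordon's inequality [Go] states that
$$\sqrt N\,\mathbb E\Phi(G)\ge w(Y)-w(X).$$
Take $X=\mathcal C\cap S^{N-1}$, and let $Y$ be the unit sphere of the first $m$ coordinates. Then $w(Y)\ge\sqrt m-1$. In the first case, Theorem 5 gives $\min_{x\in X}|\Gamma_mx|>0$, as required.

In the second case, note that $\Gamma^{\mathsf T}$ has the same law as $\Gamma$. Exchanging the roles of the two sets and using $m+1$ coordinates, we obtain
$$\min_{y\in S^m}\ \max_{x\in\mathcal C\cap S^{N-1}}\langle\Gamma_{m+1}x,y\rangle\ge\frac{\omega-\sqrt{m+1}}{\sqrt N}-\varepsilon>0 .$$
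The convex cone $\Gamma_{m+1}\mathcal C$ therefore lies in no half-space, so it equals $\mathbb R^{m+1}$. A preimage in $\mathcal C$ of the last basis vector is a nonzero element of $\ker\Gamma_m$. ∎
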